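\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathbb V}
\newcommand{\W}{\mathbb W}
\newcommand{\OO}{\mathcal O}
\newcommand{\G}{\mathcal G}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title[Minimal models and K\"ahler structures in a homotopy type]{On the number of minimal models and K\"ahler structures in a given homotopy type}
\author{Claude}
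\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the aspherical compact K\"ahler manifolds with a given linear fundamental group form finitely many deformation classes.
We also show that the homotopy type bounds the volume and the number of minimal models of any smooth projective variety of general type which carries a variation of Hodge structure of given rank with generically immersive period map, and we extend this to klt pairs.
The same bounds hold in the presence of a large complex representation of given rank.
For these varieties, this answers two questions of Martinelli, Schreieder and Tasin in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Topology and minimal models}
A variety of general type has finitely many marked minimal models \cite{BCHM}.
Martinelli, Schreieder and Tasin bounded their number in terms of the dimension and the volume \cite[Corollary 2]{MST}.
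The volume of a smooth threefold is bounded by its Betti numbers \cite{CT}, and so their result proved a conjecture of Cascini and Lazi\'c \cite{CL}.
They asked whether, in every dimension, the underlying topological space bounds the number of marked minimal models, and whether it bounds the volume \cite[Section 7]{MST}.

We answer both questions under assumptions on the fundamental group; we do not settle them in general.
Our bounds are polynomial in the homotopy invariant
$$
\beta(X):=\sup_V\frac{\dim H^*(X,V)}{\rk V},
$$
where $V$ runs through the nonzero complex local systems of finite rank on $X$.
It is at most the number of cells of any CW complex homotopy equivalent to $X$.

By a \emph{variation} we mean a polarized complex variation of Hodge structure.
It is \emph{generically immersive} if its period map is an immersion at some point.

\begin{theorem}\label{thm:vhs}
There is a constant $C(n,N)$ such that every smooth complex projective variety $X$ of dimension $n$ with a generically immersive variation of rank $N$ satisfies
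$$
\vol(X)\leq C(n,N)\cdot\beta(X)^n.
$$
\end{theorem}

The hypothesis is birationally invariant, and there is no assumption on the singularities of the minimal models of $X$.

\begin{corollary}\label{cor:models}
Let $X$ be as in Theorem \ref{thm:vhs} and of general type.
Then the number of its marked minimal models is bounded in terms of $N$ and the homotopy type of $X$.
\end{corollary}

In the following cases, the variation is provided by rigidity theorems.

\begin{corollary}\label{cor:top}
Let $M$ be a closed oriented manifold of dimension $2n\geq4$.
The volume and the number of marked minimal models are bounded on each of the following collections:
\begin{enumerate}
\item all compact K\"ahler manifolds homotopy equivalent to $M$, if $M$ has a map of nonzero degree to a smooth compact quotient of an irreducible bounded symmetric domain of dimension $n$;
\item all smooth projective varieties of general type with generically large fundamental group that are homotopy equivalent to $M$, if $\pi_1(M)$ is a lattice in a connected simple Lie group with finite centre and real rank at least two.
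\end{enumerate}
\end{corollary}

\subsection{The case of klt pairs}
The original theorem of Cascini and Lazi\'c concerns log smooth pairs of dimension three.
Theorem \ref{thm:vhs} has a logarithmic version, in which only the topology of the open part appears.

\begin{theorem}\label{thm:log}
Let $D$ be a reduced simple normal crossing divisor on a smooth complex projective variety $X$ of dimension $n$.
If $U:=X\setminus D$ carries a generically immersive variation of rank $N$ with unipotent local monodromy along $D$, then
$$
\vol(K_X+D)\leq C(n,N)\cdot\beta(U)^n.
$$
\end{theorem}

\begin{corollary}\label{cor:pairs}
In Theorem \ref{thm:log}, let $\Delta$ be a $\Q$-divisor supported on $D$, with coefficients in a finite set $I\subset[0,1)$, such that $K_X+\Delta$ is big.
Then the number of weak log canonical models of $(X,\Delta)$ is bounded in terms of $n$, $N$, $I$ and the homotopy type of $U$.
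\end{corollary}

\subsection{Finiteness of aspherical K\"ahler manifolds}
A closed manifold may carry infinitely many deformation types of projective structures, even with unbounded Chern numbers \cite{ST}.
Our main result excludes this for aspherical manifolds with linear fundamental group.
It makes no assumption on the dimension, the Kodaira dimension or the curvature.

\begin{theorem}\label{thm:aspherical}
Let $\Gamma$ be a subgroup of $\GL_N(\C)$ for some $N$.
Then the aspherical compact K\"ahler manifolds with fundamental group isomorphic to $\Gamma$ form finitely many deformation classes.
\end{theorem}

In particular, these manifolds have finitely many diffeomorphism types, Chern numbers and Hodge numbers.
Theorem \ref{thm:aspherical} may be viewed as a finiteness version, for arbitrary linear groups, of Siu's rigidity theorem for locally symmetric varieties \cite{Siu}.

A representation $\rho$ of $\pi_1(X)$ is \emph{large} if its pullback along any non-constant morphism from a smooth projective curve has infinite image, cf.\ \cite{Kol}.
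The proof of Theorem \ref{thm:aspherical} rests on the following estimate, where $\rho$ need not be semisimple, discrete or defined over a number field.

\begin{theorem}\label{thm:large}
There is a constant $C'(n,N)$ such that every smooth complex projective variety $X$ of dimension $n$ with a large representation $\rho\colon\pi_1(X)\to\GL_N(\C)$ satisfies
$$
\vol(X)\leq C'(n,N)\cdot\beta(X)^{4n+1}.
$$
\end{theorem}

Corr\^ea, Koll\'ar, Schreieder and Wang asked whether a variety of general type can fibre over the circle \cite[Question 28]{CKSW}.
Theorem \ref{thm:large} excludes this when there is a large representation.

\begin{corollary}\label{cor:circle}
The smooth projective $n$-folds $X$ of general type with a large representation of rank $N$ and with $\beta(X)\leq c$ form finitely many deformation classes.
None of them fibres smoothly over the circle.
\end{corollary}

The closest earlier work is the following.
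Eyssidieux \cite{Eys97} derived Arakelov inequalities from the Euler characteristics that we use in Section \ref{sec:chern}.
Section \ref{sec:forms} contains a twisted and quantitative form of the theorem of Popa and Schnell that one-forms on varieties of general type have zeros \cite{PS}.
Its proof follows the idea, due to Viehweg and Zuo \cite{VZ} and used in \cite{PS,Vil}, of mapping a Koszul complex to a logarithmic complex built from a pluricanonical divisor.
Section \ref{sec:higgs} follows the proof of the linear Shafarevich conjecture \cite{Eys04,EKPR}; the new point is a topological bound on the number of local systems that are needed.
Deng and Wang \cite{DW} used the same circle of ideas to prove that $(-1)^n\chi_{top}(X)\geq0$ for $X$ as in Theorem \ref{thm:large}.

\section{Preliminaries}

\subsection{Conventions and notation}
We work over $\C$; varieties and subvarieties are integral.
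Marked minimal models and weak log canonical models are counted as in \cite[Section 2.2]{MST}.
For a vector bundle $\G$ and a $\Q$-divisor class $B$, we say that $\G\langle B\rangle$ is nef, or ample, if $\OO(1)+B$ has this property on the bundle $\mathbb P(\G)$ of one-dimensional quotients.

If $L$ is big and $H$ is nef and big on an $n$-dimensional projective variety, then Fujita approximation and the Hodge index inequality give
\begin{equation}\label{eq:KT}
\vol(L)\cdot(H^n)^{n-1}\leq(L\cdot H^{n-1})^n,
\end{equation}
see \cite[Theorems 1.6.1 and 11.4.4]{Laz}.

\subsection{Variations of Hodge structure}\label{subsec:vhs}
Let $(X,D)$ and $U$ be as in Theorem \ref{thm:log}, where $D=0$ is allowed.
Let $\V$ be a variation on $U$ with unipotent local monodromy, and let $E^p$ be the graded pieces of the Hodge filtration on its canonical extension to $X$.
They are vector bundles, whose formation commutes with tensor products.
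The \emph{Griffiths class} of $\V$ is the integral class
$$
H_\V:=\sum_p p\cdot c_1(E^p).
$$
We use the following standard facts, see \cite{CKS,Kol85,Sai} and, for $D=0$, \cite{Sim92}.
\begin{itemize}
\item[(V1)] We have $\sum_p\ch(E^p)=\rk\V$ in $H^*(X,\Q)$.
\item[(V2)] The class $H_\V$ is nef, and it is big if $\V$ is generically immersive.
\item[(V3)] The dimension of $H^*(U,\V)$ is the sum over $m$ of the total dimensions of the hypercohomology of the complexes
$$
E^m\to E^{m-1}\otimes\Omega^1_X(\log D)\to E^{m-2}\otimes\Omega^2_X(\log D)\to\cdots.
$$
\end{itemize}
If $E^p=0$, then $\V$ is the direct sum of its parts of Hodge degree below and above $p$.
After shifting summands, which does not change $H_\V$, we may thus assume that the Hodge degrees of a variation of rank $N$ lie in $[0,N-1]$.

\subsection{Higgs bundles}\label{subsec:higgs}
We recall some results of Corlette and Simpson from \cite{Sim92}.
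A semisimple representation $\tau$ of the fundamental group of a smooth projective variety $X$ has a harmonic metric.
Its flat connection decomposes as $D=D'+D''$, where $D'=\partial+\theta^*$ and $D''=\db+\theta$, and $\nabla:=\partial+\db$ is unitary.
This identifies semisimple representations with polystable Higgs bundles $(E,\theta)$ with vanishing rational Chern classes, compatibly with pullbacks.
The harmonic forms are the forms killed by $D'$, $D''$ and their adjoints, and they compute the cohomology of each of $D$, $D'$ and $D''$.
A $D'$-exact and $D''$-closed form is $D'D''$-exact.

\begin{lemma}\label{lem:nef}
Let $(E,\theta)$ correspond to a semisimple representation of rank $N$.
Then there is a variation $\V$ of rank $N$ on $X$ such that $\End(E)\langle2H_\V\rangle$ is nef.
\end{lemma}

\begin{proof}
As $t\to0$, the Higgs bundles $(E,t\theta)$ converge in the moduli space to the Higgs bundle $(E_0,\theta_0)$ of a variation $\V$ \cite[Theorem 3]{Sim92}.
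The curvature of $E_0$ in the direction $v$ is $\theta_0(v)^*\theta_0(v)-\theta_0(v)\theta_0(v)^*$.
Its eigenvalues have absolute value at most $\tr(\theta_0(v)\theta_0(v)^*)$.
Taking traces on the Hodge bundles shows that $H_\V$ is represented by $\frac{i}{2\pi}\tr(\theta_0\wedge\theta_0^*)$.
Hence $\End(E_0)\langle2H_\V\rangle$ is nef.

The moduli space is a good quotient of the scheme of framed semistable Higgs bundles, which carries a universal bundle $\mathcal E$ \cite[Section 6]{Sim94}.
Fix an ample $\Q$-divisor $A$.
The set of points $s$ where $\End(\mathcal E_s)\langle2H_\V+A\rangle$ is not ample is closed and invariant, and so its image in the moduli space is closed.
This image does not contain $(E_0,\theta_0)$, because the bundles above that point are iterated extensions of direct summands of $E_0$.
It therefore misses $(E,t\theta)$ for small $t$.
Thus $\End(E)\langle2H_\V+A\rangle$ is ample for every $A$.
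\end{proof}

\subsection{The reductive Shafarevich morphism}
We need the following form of the main step in Eyssidieux's proof of the reductive Shafarevich conjecture, see \cite[Section 5]{Eys04} and also \cite{EKPR,DYK}.

\begin{theorem}[Eyssidieux]\label{thm:eys}
Let $X$ be a smooth projective variety and let $N\geq1$.
There is a morphism $sh\colon X\to S$ to a normal projective variety, a finite surjective morphism $\pi\colon X'\to X$ from a normal variety, sections $\eta_1,\dots,\eta_m$ of $\pi^*\Omega^1_X$, and Higgs fields $\theta_1,\dots,\theta_l$ of semisimple representations of rank $N$, with the following properties.
\begin{enumerate}
\item If $Z$ is a smooth projective variety which maps to a fibre of $sh$, then all semisimple representations of $\pi_1(X)$ of rank $N$ become trivial on one finite \'etale cover of $Z$.
\item The class of the closed form $\sum_j i\eta_j\wedge\bar\eta_j+\sum_j\lambda_j\pi^*i\tr(\theta_j\wedge\theta_j^*)$ is the pullback of a K\"ahler class on $S$, for suitable $\lambda_j>0$.
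\end{enumerate}
\end{theorem}

The $\eta_j$ come from harmonic maps to buildings.
If $Z\subset X'$ is a subvariety, then $\pi|_Z$ is an immersion at a general point $z$, and we regard $T_zZ$ as a subspace of $T_{\pi(z)}X$.
The form in (2) is semipositive.
By (2), it vanishes on the fibres of $sh\circ\pi$, and it has rank at least $\dim sh(\pi(Z))$ at some point of $Z$.
Hence, for general $z\in Z$,
\begin{equation}\label{eq:kernel}
T_zZ\cap\bigcap_j\ker\eta_j\cap\bigcap_j\ker\theta_j=\ker d(sh\circ\pi|_Z)_z .
\end{equation}

\subsection{A vanishing theorem}
We use the following version of the Akizuki--Nakano theorem, see \cite[Section 6]{EV} and \cite{AMPW}.

\begin{theorem}\label{thm:vanishing}
Let $Y$ be a smooth projective $n$-fold and let $M$ be a line bundle on $Y$.
Suppose that $M\sim_\Q A+\Delta$, where $A$ is an ample $\Q$-divisor and $\Delta$ has coefficients in $(0,1)$ and simple normal crossing support $D$.
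Then $H^q(Y,\Omega^p_Y(\log D)\otimes M^{-1})=0$ for $p+q<n$.
\end{theorem}

\section{Chern numbers and twisted Betti numbers}\label{sec:chern}

In this section we bound the intersection numbers of the Chern classes with the Griffiths class.
No positivity is needed for this.

Let $\W$ be a variation as in Section \ref{subsec:vhs}, with nonnegative Hodge degrees.
We put $\ch_y(\W):=\sum_py^p\ch(E^p)$ and
$$
P_\W(y):=\int_X\ch_y(\W)\cdot\prod_{i=1}^n(1-ye^{x_i})\cdot\td(X),
$$
where $x_1,\dots,x_n$ are the Chern roots of $\Omega^1_X(\log D)$.
By Riemann--Roch, the coefficient of $y^m$ in $P_\W$ is the Euler characteristic of the $m$-th complex in (V3).
Hence the sum of the absolute values of the coefficients satisfies
\begin{equation}\label{eq:norm}
\|P_\W\|\leq\rk(\W)\cdot\beta(U).
\end{equation}

\begin{proposition}\label{prop:chern}
Let $\V$ have rank $R$ and Hodge degrees in $[0,w]$.
Then, for $0\leq k\leq n$,
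$$
\left|c_{n-k}(\Omega^1_X(\log D))\cdot H_\V^k\right|\leq\binom{n+kw}{2k}(2R)^k\beta(U).
$$
The left hand side vanishes if $P_{\V^{\otimes j}}=0$ for $0\leq j\leq k$.
\end{proposition}

\begin{proof}
Let $r(y):=\sum_py^p\rk E^p$ and $u:=\ch_y(\V)-r(y)$.
The coefficients of $u$ have positive cohomological degree, and $u(1)=0$ by (V1).
Thus $u=(y-1)v$, where $v(1)$ equals $H_\V$ up to classes of higher degree.
Using $1-ye^x=(1-e^x)+(1-y)e^x$, we write
$$
\prod_i(1-ye^{x_i})=\sum_{j=0}^n(1-y)^j\lambda_j ,
$$
where $\lambda_j$ equals $(-1)^{n-j}c_{n-j}(\Omega^1_X(\log D))$ up to classes of higher degree.
For degree reasons, $u^k\lambda_j=0$ if $j<k$.
Therefore,
\begin{align*}
Q(y)&:=\int_Xu^k\prod_i(1-ye^{x_i})\td(X)\\
&\equiv(-1)^nc_{n-k}(\Omega^1_X(\log D))\cdot H_\V^k\cdot(y-1)^{2k}\mod(y-1)^{2k+1}.
\end{align*}
On the other hand, $\ch_y$ is multiplicative, and so
$$
Q=\sum_{j=0}^k\binom kj(-r)^{k-j}P_{\V^{\otimes j}}.
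$$
This polynomial has degree at most $n+kw$, and $\|Q\|\leq(2R)^k\beta(U)$ by (\ref{eq:norm}).
The coefficient of $(y-1)^{2k}$ in $y^m$ is $\binom m{2k}$, which concludes the proof.
\end{proof}

\section{Twisted one-forms with isolated zeros}\label{sec:forms}

Throughout this section, $X$ is a smooth projective variety of dimension $n$.

\begin{proposition}\label{prop:zeros}
Let $f\colon\Sigma\to X$ be a finite surjective morphism from a variety and let $L$ be a nef line bundle on $\Sigma$.
If $f^*\Omega^1_X\otimes L$ has a section $\sigma$ with finitely many zeros, then
$$
\deg(f)\cdot\vol(X)\leq n^n\cdot c_n(f^*\Omega^1_X\otimes L).
$$
\end{proposition}

\begin{proof}
Let $\mathcal I$ be the ideal of the zero scheme of $\sigma$.
Choose a resolution $Y\to\Sigma$ with $\mathcal I\cdot\OO_Y=\OO_Y(-E)$, and let $g\colon Y\to X$ be the induced morphism.
On $Y$ we have $\sigma=s_E\sigma_0$, where $s_E$ is the canonical section of $\OO_Y(E)$ and $\sigma_0$ is a nowhere vanishing section of $g^*\Omega^1_X\otimes L(-E)$.
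The top Chern class of this bundle is zero.
As $E$ maps to a finite subset of $\Sigma$, we obtain
$$
e:=c_n(f^*\Omega^1_X\otimes L)=-(-E)^n ,
$$
which is the sum of the Hilbert--Samuel multiplicities of $\mathcal I$.
So $\OO_\Sigma/\mathcal I^{nk}$ has length $n^nek^n/n!+O(k^{n-1})$.

Assume for a contradiction that $\vol(f^*K_X)>n^ne$.
Then $g^*K_X-nE$ is big.
After blowing up $Y$ further, we can write $g^*K_X-nE\sim_\Q A+F+\Delta$, where $A$ is an ample $\Q$-divisor, $F$ is an effective integral divisor, and $\Delta$ has coefficients in $(0,1)$ and simple normal crossing support $D$.
Put $M:=g^*K_X-nE-F$ and consider the complexes with terms
\begin{align*}
\mathcal K^p&:=g^*(\Omega^p_X\otimes\omega_X^{-1})\otimes L^{p-n}((n-p)E),\\
\mathcal T^p&:=\Omega^p_Y(\log D)\otimes M^{-1}\otimes L^{p-n},
\end{align*}
for $0\leq p\leq n$, with differentials $\sigma_0\wedge$ and $\sigma\wedge$, respectively.
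Pullback of forms, followed by multiplication with $s_E^ps_F$ in degree $p$, defines a morphism of complexes $\mathcal K\to\mathcal T$.
It is nonzero on $\mathcal K^n=\OO_Y$.

The complex $\mathcal K$ is exact, because $\sigma_0$ has no zeros.
Hence the image of $1\in H^0(\mathcal K^n)$ is a nonzero element in the kernel of $H^0(\mathcal T^n)\to\mathbb H^n(\mathcal T)$.
However, $L$ is nef, and so Theorem \ref{thm:vanishing} gives $H^q(\mathcal T^p)=0$ for $p+q<n$.
This implies that $H^0(\mathcal T^n)\to\mathbb H^n(\mathcal T)$ is injective, a contradiction.
\end{proof}

The next result produces such sections while keeping track of the twist.
It will be important that the bound depends neither on $m$ nor on the degree of $\pi$.

\begin{proposition}\label{prop:criterion}
Let $\G$ be a vector bundle of rank $r\geq1$ on $X$ with vanishing rational Chern classes, and let $B$ be a nef divisor such that $\G\langle B\rangle$ is nef.
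Let $\pi\colon X'\to X$ be a finite surjective morphism from a variety, and let
$$
\varphi\colon\pi^*T_X\longrightarrow\pi^*\G\oplus\OO_{X'}^m
$$
be a morphism whose rank at the general point of any subvariety $Z\subset X'$ is at least $\dim Z$.
Then, with $q:=r+n$ and $d:=q(r-1)$,
$$
\vol(X)\leq n^n\sum_{k=0}^n\binom{d+k}kq^k\cdot c_{n-k}(\Omega^1_X)\cdot B^k .
$$
\end{proposition}

\begin{proof}
By continuity, we may add a small ample $\Q$-divisor to $B$ and assume that $B$ and $\G\langle B\rangle$ are ample.

Let $P$ be the $q$-fold fibre product of $\mathbb P(\G)$ over $X$.
It has relative dimension $d$, and it carries tautological line subbundles $\OO(-\xi_1),\dots,\OO(-\xi_q)$ of the pullback of $\G^\vee$.
The locus where these fail to span has codimension $q-r+1=n+1$.
The class $\ell:=\sum_i(\xi_i+B)$ is ample.
Let $\Sigma_0\subset P$ be the intersection of $d$ general members of a sufficiently large multiple of $\ell$.
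Then $\Sigma_0$ avoids that locus.
It is also finite over $X$, because containing a given positive-dimensional subvariety of a fibre imposes more than $n$ conditions on the members of our linear system.

The classes $\ell$ and $\ell-\xi_i=B+\sum_{j\neq i}(\xi_j+B)$ are ample on $\Sigma_0$.
An ample $\Q$-divisor becomes $\Q$-linearly equivalent to a globally generated line bundle on a finite cover: embed by a multiple and pull back along a power map of projective space, cf.\ \cite[Theorem 4.1.10]{Laz}.
Torsion line bundles become trivial on a further cover.
We thus find a finite cover $\Sigma\to\Sigma_0$, such that $f\colon\Sigma\to X$ factors through $X'$, and a line bundle $L$ of class $\ell$ on $\Sigma$, such that $L$ and all $L(-\xi_i)$ are globally generated.
Then
$$
\mathcal F:=(f^*\G^\vee\oplus\OO_\Sigma^m)\otimes L
$$
is globally generated.

The transpose of $\varphi$ gives a map $\psi\colon\mathcal F\to f^*\Omega^1_X\otimes L$.
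By assumption, the locus where $\psi$ has rank $j$ has dimension at most $j$.
So the kernel of $\psi$, viewed as a subset of the total space of $\mathcal F$, has dimension at most $\rk\mathcal F$.
A general section $s$ of $\mathcal F$ meets this subset in finitely many points, and Proposition \ref{prop:zeros} applies to $\psi(s)$.
It gives
$$
\deg(f)\cdot\vol(X)\leq n^n\sum_kf^*c_{n-k}(\Omega^1_X)\cdot L^k .
$$

It remains to compute the right hand side.
The Chern classes of $\G$ vanish, and so $\xi_i^r=0$ and $(\sum\xi_i)^{d+1}=0$ in rational cohomology.
Let $\delta$ be the degree of $(\sum\xi_i)^d$ on a fibre of $P\to X$.
For $\gamma\in H^{2n-2k}(X,\Q)$, we find
$$
\ell^{d+k}\cdot\gamma=\binom{d+k}kq^k\delta\cdot(B^k\cdot\gamma).
$$
The class of $\Sigma_0$ is a multiple of $\ell^d$.
Comparing with the case $k=0$ yields $L^k\cdot f^*\gamma=\deg(f)\binom{d+k}kq^k(B^k\cdot\gamma)$, as required.
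\end{proof}

\section{Higgs fields of large representations}\label{sec:higgs}

In this section we construct the map $\varphi$ of Proposition \ref{prop:criterion} from a large representation, with a topological bound on the rank of $\G$.

Fix a smooth projective variety $X$ and an integer $N\geq1$.
A \emph{pair} $(\tau,\alpha)$ consists of a semisimple representation $\tau$ of rank $N$ and a harmonic one-form $\alpha$ with values in $\End(\tau)$.
Let $(E,\theta)$ be the Higgs bundle of $\tau$, put $\Theta:=[\theta,\cdot\,]$, and let $\alpha=a+b$ be the decomposition into types $(1,0)$ and $(0,1)$.
The equations $D'\alpha=D''\alpha=0$ imply
\begin{equation}\label{eq:harmonic}
\partial a=0,\qquad\db b=0,\qquad\db a=-\Theta b,\qquad\partial b=-\Theta^*a .
\end{equation}
Let $\G_{\tau,\alpha}$ be the bundle $\End(E)\oplus\End(E)$ with the holomorphic structure $(x,y)\mapsto(\db x,\db y+[b,x])$.
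It is an extension of $\End(E)$ by itself.
By (\ref{eq:harmonic}),
$$
\varphi_{\tau,\alpha}:=(\theta,a)\colon T_X\longrightarrow\G_{\tau,\alpha}
$$
is holomorphic.
The complex conjugate $(\bar\tau,\bar\alpha)$ is again a pair, and the $(1,0)$-part of $\bar\alpha$ is $\bar b$.

We denote by $\{\,,\}$ the sesquilinear pairing on $\End(E)$-valued forms given by the harmonic metric and the wedge product.

\begin{lemma}\label{lem:closed}
The form $\omega_{\tau,\alpha}:=i\tr(\theta\wedge\theta^*)+i\{a,a\}-i\{b,b\}$ is closed and semipositive.
Its kernel is $\ker\varphi_{\tau,\alpha}\cap\ker\varphi_{\bar\tau,\bar\alpha}$.
\end{lemma}

\begin{proof}
Each of the three terms is semipositive, which gives the description of the kernel.
The first term is closed because $\nabla\theta=0$.
By (\ref{eq:harmonic}),
$$
\{\nabla a,a\}=-\{\Theta b,a\}=\{b,\Theta^*a\}=-\{b,\nabla b\}.
$$
Conjugating gives $\{a,\nabla a\}=-\{\nabla b,b\}$, and so $d\{a,a\}=d\{b,b\}$.
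\end{proof}

\begin{proposition}\label{prop:structure}
Suppose that $X$ has a large representation $\rho$ of rank $N$, and let $\pi\colon X'\to X$ and $\eta_1,\dots,\eta_m$ be as in Theorem \ref{thm:eys}.
Then there are pairs $(\tau_j,\alpha_j)$, $j=1,\dots,s$, with $1\leq s\leq2b_2(X)$, such that
$$
\varphi:=\left((\varphi_{\tau_j,\alpha_j})_j,(\eta_j)_j\right)\colon\pi^*T_X\longrightarrow\bigoplus_j\pi^*\G_{\tau_j,\alpha_j}\oplus\OO_{X'}^m
$$
is injective on $T_zZ$ for every subvariety $Z\subset X'$ and general $z\in Z$.
\end{proposition}

\begin{proof}
We first work with all pairs at once, and reduce their number at the end.

\medskip
\textbf{Step 1.}
Let $C\to X$ be a morphism from a smooth projective curve on which all semisimple representations of rank $N$ are trivial.
If $\alpha|_C=0$ for every pair $(\tau,\alpha)$, then $C\to X$ is constant.

\begin{proof}
We use the formality argument of Goldman--Millson and Simpson \cite[Section 3]{Sim92}.
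Let $\tau$ be the semisimplification of $\rho$.
A smooth splitting of a Jordan--H\"older filtration identifies $\rho$ with a flat connection $D+\gamma$ on the bundle of $\tau$.
Here $\gamma=\sum_{k\geq1}\gamma_k$, and $\gamma_k$ takes values in the summand of $\End(\tau)$ which lowers the filtration index by $k$.

Suppose that $D'\gamma_j=0$ for $j<k$.
Then $D\gamma_k=-\sum_j\gamma_j\wedge\gamma_{k-j}$ is $D'$-closed.
So $D'\gamma_k$ is $D''$-closed, and it equals $D'D''u=D'Du$ for some section $u$ of the same summand.
A unipotent gauge transformation replaces $\gamma_k$ by $\gamma_k-Du$ without changing the lower terms.
By induction, we may assume that $D'\gamma=0$.

Then $\gamma=\alpha+D'u$, with $\alpha$ harmonic.
On $C$, the representation $\tau$ is trivial, its harmonic metric is constant, and $\gamma|_C=\partial u$.
Flatness gives $\db\partial u=0$ on $C$, and so $u|_C$ is constant.
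Thus $\rho$ is trivial on $C$, and the claim follows as $\rho$ is large.
\end{proof}

We call a vector in $\pi^*T_X$ \emph{null} if it is killed by all $\eta_j$ and all $\varphi_{\tau,\alpha}$.
The null vectors form a Zariski closed subset.

\medskip
\textbf{Step 2.}
For every subvariety $Z\subset X'$ and general $z\in Z$, the space $T_zZ$ contains no nonzero null vector.

\begin{proof}
Suppose that this fails for $Z$.
By (\ref{eq:kernel}), it then fails for a component of a general fibre of $sh\circ\pi|_Z$, and so we may assume that $Z$ maps to a point of $S$.
By Theorem \ref{thm:eys}, there is a generically finite surjection $\widetilde Z\to Z$ from a smooth projective variety on which all semisimple representations of rank $N$ are trivial.
For each pair, the pullback of $\alpha$ to $\widetilde Z$ is then a matrix of $\partial$- and $\db$-closed one-forms.
Let $W\subset H^1(\widetilde Z,\C)$ be the span of the entries of all these matrices.

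The classes of the forms $\alpha$ fill out $H^1(X,\End\tau)$, and $\Aut(\C)$ permutes the semisimple representations of rank $N$.
So $W$ is stable under $\Aut(\C)$, and hence defined over $\Q$.

For $t\in\C^*$, the form $ta+b$ is closed for the operator $D''$ of the Higgs bundle $(E,t\theta)$.
Its harmonic representative $\alpha_t$ is part of a pair $(\tau_t,\alpha_t)$.
On $\widetilde Z$, the flat sections of $\tau$ and of $\tau_t$ are both the holomorphic sections of $E$.
The pullbacks of $\alpha_t$ and $ta+b$ are harmonic and have the same Dolbeault class, and so they are equal.
Hence $W$ is the sum of its parts of types $(1,0)$ and $(0,1)$.

We conclude that $W=h^*H^1(A,\C)$ for a morphism $h\colon\widetilde Z\to A$ to an abelian variety.
The holomorphic forms in $W$ are spanned by the entries of the forms $a$, which kill the null vectors.
So $h$ has positive-dimensional fibres.
A general curve in a general fibre contradicts Step 1.
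\end{proof}

\medskip
\textbf{Step 3.}
At most $2b_2(X)$ pairs suffice.

\begin{proof}
By Noetherianity, the null vectors are cut out by the $\eta_j$ and finitely many pairs.
Let $\omega_1,\dots,\omega_l$ be the forms of these pairs from Lemma \ref{lem:closed}, and put $\omega_0:=\sum i\eta_j\wedge\bar\eta_j$.
By Carath\'eodory's theorem,
$$
\sum_{j=1}^l[\omega_j]=\sum_{j\in J}\lambda_j[\omega_j]\in H^2(X,\R)
$$
for some $\lambda_j>0$ and some subset $J$ with at most $b_2(X)$ elements.

On a resolution of a subvariety $Z\subset X'$, the forms $\omega_0+\sum_{j\geq1}\omega_j$ and $\omega_0+\sum_{j\in J}\lambda_j\omega_j$ are smooth, closed, semipositive and cohomologous.
The first one has positive volume by Step 2.
So the second one is positive definite on a nonempty open set.
By Lemma \ref{lem:closed}, the pairs in $J$ and their conjugates have the required property.
If $J$ is empty, we add an arbitrary pair.
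\end{proof}

This finishes the proof of Proposition \ref{prop:structure}.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorems \ref{thm:vhs} and \ref{thm:log}]
We may assume that $K_X+D$ is big and that the Hodge degrees lie in $[0,N-1]$.
By (V2), the integral class $H_\V$ is nef and big, and so $H_\V^n\geq1$.
Inequality (\ref{eq:KT}) and Proposition \ref{prop:chern} with $k=n-1$ give
$$
\vol(K_X+D)\leq\left(\binom{n+(n-1)(N-1)}{2n-2}(2N)^{n-1}\beta(U)\right)^n .
$$
Theorem \ref{thm:vhs} is the case $D=0$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:models} and \ref{cor:pairs}]
Corollary \ref{cor:models} follows from Theorem \ref{thm:vhs} and \cite[Corollary 2]{MST}.
In Corollary \ref{cor:pairs}, the pair $(X,\Delta)$ is $\epsilon$-log canonical for some $\epsilon>0$ that depends only on $I$.
The volumes of such pairs of dimension $n$ with coefficients in $I$ have no accumulation point \cite{Fil}.
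As $\vol(K_X+\Delta)\leq\vol(K_X+D)$, Theorem \ref{thm:log} leaves finitely many values, and \cite[Corollary 5]{MST} applies to each of them.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:top}]
In case (1), the harmonic representative of the given map is surjective, and hence holomorphic or antiholomorphic \cite{Siu}.
So $X$ is generically finite over a locally symmetric variety.
In particular, it is projective and of general type.
The pullback of the variation attached to the adjoint representation is generically immersive.

In case (2), the adjoint representation is rigid \cite{Mar}, and so it underlies a variation \cite[Lemma 4.5]{Sim92}.
It has discrete image and finite kernel.
The period map therefore descends to a morphism from $X$ to a complex space, and the fundamental groups of its fibres have finite image in $\pi_1(X)$.
As $\pi_1(X)$ is generically large, the variation is generically immersive.

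In both cases the rank depends only on $M$, and we conclude by Theorem \ref{thm:vhs} and Corollary \ref{cor:models}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:large}]
Write $\beta:=\beta(X)$.
Choose pairs as in Proposition \ref{prop:structure} and put $\G:=\bigoplus_j\G_{\tau_j,\alpha_j}$.
This bundle has vanishing rational Chern classes and rank $r\leq4N^2\beta$.
Let $\V$ be the direct sum of the variations that Lemma \ref{lem:nef} attaches to the $\tau_j$.
It has rank $R\leq2N\beta$, and we may assume that its Hodge degrees lie in $[0,N-1]$.
Griffiths classes are nef and extensions preserve nefness, and so $\G\langle2H_\V\rangle$ is nef.

We apply Proposition \ref{prop:criterion} with $B=2H_\V$.
Since $\binom{d+k}k\leq q^{2k}$, it gives
\begin{equation}\label{eq:main}
\vol(X)\leq n^n\sum_{k=0}^n\left(2(r+n)^3\right)^k\left|c_{n-k}(\Omega^1_X)\cdot H_\V^k\right| .
\end{equation}
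By Proposition \ref{prop:chern}, the $k$-th term is at most $\beta^{4k+1}$ times a constant that depends only on $n$ and $N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:circle}]
There is no rational curve on $X$, and so $K_X$ is nef.
The first claim thus follows from Theorem \ref{thm:large} and \cite[Corollary 9]{MST}.
Suppose that $X$ is the mapping torus of a diffeomorphism.
The mapping tori of its powers are \'etale covers of $X$, with large representations of rank $N$.
They are homotopy equivalent to complexes with a bounded number of cells, but their volumes are unbounded.
This contradicts Theorem \ref{thm:large}.
\end{proof}

For Theorem \ref{thm:aspherical}, we need a further consequence of (\ref{eq:main}).
Note that a contractible K\"ahler manifold contains no positive-dimensional compact subvariety.
So an aspherical compact K\"ahler manifold has no rational curves, and any faithful representation of its fundamental group is large.

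\begin{lemma}\label{lem:normal}
Let $Y$ be an aspherical smooth projective variety of general type whose fundamental group $Q$ is linear over $\C$.
Then $Q$ has no nontrivial abelian normal subgroup.
\end{lemma}

\begin{proof}
By (\ref{eq:main}) and the last assertion of Proposition \ref{prop:chern}, there is a variation $\W$ on $Y$ with $P_\W\neq0$.
So one of the complexes in (V3) has nonzero Euler characteristic.
By Atiyah's $L^2$-index theorem and the K\"ahler identities for $\W$, the universal cover of $Y$ carries a nonzero square integrable harmonic form with values in $\W$.
Hence some $L^2$-Betti number of $Q$, twisted by the monodromy representation $W$, is nonzero.
These numbers are the dimensions of the modules $\operatorname{Tor}_i^{\C Q}(\mathcal U,W)$, where $\mathcal U$ is the algebra of operators affiliated with the von Neumann algebra of $Q$, cf.\ \cite[Chapters 1 and 8]{Lue}.

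We now argue as in the vanishing theorems of Rosset and Cheeger--Gromov.
Let $A\subset Q$ be an abelian normal subgroup and let $1\neq g\in A$.
Some nonzero polynomial in $g$ annihilates $W$.
This element is central in $\C A$.
It is invertible in $\mathcal U$, because $Q$ is torsion free and so $g$ has infinite order.
Thus $\operatorname{Tor}_*^{\C A}(\mathcal U,W)=0$.
The Hochschild--Serre spectral sequence gives $\operatorname{Tor}_*^{\C Q}(\mathcal U,W)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:aspherical}]
Let $X$ be an aspherical compact K\"ahler manifold with $\pi_1(X)=\Gamma$ and K\"ahler form $\omega$.
The group $\Gamma$ is torsion free and determines $n=\dim X$.
We will deform $X$ to a member of a bounded family of projective manifolds.

\medskip
\textbf{Step 1.}
There is an abelian normal subgroup $\Lambda\subset\Gamma$ with the following properties.
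\begin{enumerate}
\item The group $\Gamma/\Lambda$ is linear and virtually torsion free, and the class of $\Gamma$ in $H^2(\Gamma/\Lambda,\Lambda)$ is torsion.
\item Let $\Gamma_0\supset\Lambda$ be any normal subgroup of finite index in $\Gamma$ with $\Gamma_0/\Lambda$ torsion free.
Then the associated cover $X_0$ is a smooth fibration in complex tori with lattice $\Lambda$ over an aspherical smooth projective variety $Y$ of general type, and $\Gamma/\Gamma_0$ preserves this fibration.
\end{enumerate}

\begin{proof}
By \cite[Th\'eor\`eme 1]{CCE}, a compact K\"ahler manifold with a generically large linear representation has a finite \'etale cover which is bimeromorphic to a smooth torus fibration $p\colon W\to S$ over a smooth variety of general type.
We may assume that this cover $X_1\to X$ is Galois.
As $X_1$ has no rational curves, the bimeromorphic map is a morphism $g\colon W\to X_1$.
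On each fibre $T$ of $p$, the form $g^*\omega$ is semipositive and has positive volume.
Since $T$ is a torus, its class is a K\"ahler class.
Thus $g|_T$ is finite, and $g^*\omega$ defines a real polarization on $R^1p_*\mathbb Z$.

Let $V\subset X_1$ be a ball.
Then $g^{-1}(V)$ is simply connected, and its period map to Siegel space is constant on the fibres of $g$.
Therefore $T_{W/S}=g^*\mathcal F$ for a vector bundle $\mathcal F$ on $X_1$, and $dg$ descends to a map $\mathcal F\to T_{X_1}$.
This map is injective at every point $x$.
Otherwise, there is a local section of $\mathcal F$, nonzero at $x$, whose vector field vanishes at $x$.
Its lift to $W$ has no zero on $g^{-1}(x)$, and its flow preserves the finite sets $g^{-1}(x)\cap T$, which is absurd.

So $\mathcal F$ is a regular foliation whose leaves are \'etale images of the tori $T$.
The fibration $p$ is the Iitaka fibration of $W$, because $K_W$ is the pullback of the sum of $K_S$ and a nef class.
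Hence $\mathcal F$ descends to $X$.

Put $\Lambda:=\pi_1(T)$.
The class of $g^*\omega$ satisfies the hard Lefschetz theorem on the fibres of $p$.
By Deligne's criterion, the Leray spectral sequence of $p$ with coefficients in the local system $\Lambda_\Q$ degenerates.
We obtain a crossed homomorphism $\pi_1(W)\to\Lambda_\Q$ which restricts to the identity on $\Lambda$.
In particular, $\Lambda$ injects into $\Gamma$.
It is the fundamental group of a general leaf in $X_1$, and so it is normal in $\Gamma$.
By transfer, there is also a crossed homomorphism $c\colon\Gamma\to\Lambda_\Q$ which is the identity on $\Lambda$.
It takes values in $\frac1m\Lambda$ for some $m$, and so $m$ kills the extension class.
The subgroup $c^{-1}(0)$ maps isomorphically onto a subgroup of finite index in $\Gamma/\Lambda$.
This proves (1).

For (2), let $L$ be a leaf in $X_0$.
It is an \'etale image of some $T$, and so $\pi_1(L)$ is torsion free and contains $\Lambda$ with finite index.
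Thus it injects into $\Gamma_0$, and it equals $\Lambda$ because $\Gamma_0/\Lambda$ is torsion free.
Hence $L\simeq T$.
All leaves have the same volume, and so their holonomy is finite \cite{Eps} and then trivial.
We get a smooth torus fibration $X_0\to Y$.
The manifold $Y$ is K\"ahler by fibre integration, and it is aspherical because $\Lambda$ injects into $\Gamma_0$.
It has a finite \'etale cover which is bimeromorphic to a finite \'etale cover of $S$, and so it is projective and of general type.
\end{proof}

\medskip
\textbf{Step 2.}
We may assume that $\Lambda$ is the unique maximal abelian normal subgroup of $\Gamma$.

\begin{proof}
The preimage in $\Gamma$ of the maximal finite normal subgroup of $\Gamma/\Lambda$ is a Bieberbach group.
Let $\Lambda_0\supset\Lambda$ be its translation lattice.
By Lemma \ref{lem:normal}, applied to $Y$, every abelian normal subgroup of $\Gamma$ has finite image in $\Gamma/\Lambda$.
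It therefore lies in this Bieberbach group, and hence in $\Lambda_0$.

The finite normal subgroup $\Lambda_0/\Lambda$ of $\Gamma/\Lambda$ commutes with the torsion free normal subgroup $\pi_1(Y)=\Gamma_0/\Lambda$.
So it acts on $Y$ by automorphisms which are homotopic to the identity.
The centre of $\pi_1(Y)$ is trivial by Lemma \ref{lem:normal}, and so this action is trivial by Borel's theorem \cite{Bor}.
Thus $\Lambda_0/\Lambda$ acts on the fibres of $X_0\to Y$, and it does so by translations.
The quotient is a Galois \'etale cover of $X$ and a smooth torus fibration over $Y$ with lattice $\Lambda_0$.
We repeat Step 1 with this quotient in place of $X_1$ and $W$.
\end{proof}

Now $\Lambda$ depends only on $\Gamma$.
We fix $\Gamma_0$ and an integer $m\geq1$ which kills the extension class, both independently of $X$, and we put $G:=\Gamma/\Gamma_0$.
Let $f\colon X_0\to Y$ be the torus fibration and let $J\to Y$ be its Jacobian fibration.

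\medskip
\textbf{Step 3.}
After deforming $X$, without changing $Y$, we may assume that $X_0$ is a $G$-equivariant $J$-torsor of order dividing $m$, and that $J$ is polarized by an integral form $\psi$ on $\Lambda$ from a finite set which depends only on $\Gamma$.

\begin{proof}
The first deformation is the one used in \cite[Section 2]{CHL}.
The exponential sequence gives an exact sequence
$$
H^1_G(Y,\operatorname{Lie}J)\xrightarrow{\exp}H^1_G(Y,J)\longrightarrow H^2_G(Y,\Lambda)=H^2(\Gamma/\Lambda,\Lambda),
$$
in which $[X_0]$ maps to the extension class.
So $m[X_0]=\exp(v)$ for some $v$.
The classes $[X_0]-\exp(tv/m)$, $t\in\C$, define a holomorphic family of equivariant torsors.
The group $G$ acts freely on each of them, since $\Gamma$ is torsion free.
For $t=1$, the torsor is killed by $m$, and so it is induced from an equivariant torsor under the local system $\frac1m\Lambda/\Lambda$.
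From now on we keep this finite torsor fixed.

The variation of Hodge structure on $\Lambda$ is polarized by a real $\Gamma$-invariant alternating form $\psi_0$.
The nondegenerate invariant alternating forms are the complement of a real hypersurface in a vector space defined over $\Q$.
This complement has finitely many connected components, and we choose an integral form in each of them.
The identity component of $\Aut_\Gamma(\Lambda_\R)$ acts transitively on each component.
Indeed, its orbits are open, because any invariant alternating form can be written as $\psi_0(u\,\cdot,\cdot)+\psi_0(\cdot,u\,\cdot)$ with $u\in\End_\Gamma(\Lambda_\R)$, and likewise at every other point.
Moving the Hodge filtration along a path in this group deforms $J$, and with it $X_0$, equivariantly.
At the end of a suitable path, the polarization is one of the chosen forms.
\end{proof}

\medskip
\textbf{Step 4.}
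The manifolds $X$ obtained in Step 3 form a bounded family.

\begin{proof}
Put $k:=\dim Y$.
As $Y$ is of general type and has no rational curves, $K_Y$ is ample.
The linear group $\Gamma_0/\Lambda$ is fixed and determines the homotopy type of $Y$.
So $K_Y^k$ is bounded by Theorem \ref{thm:large}.

Let $\Theta$ be the pullback of the Poincar\'e bundle along the graph of the polarization of $J$.
It is $G$-linearized, and its first Chern class is represented by the flat semipositive form $2\psi$, whose $(n-k+1)$-th power is zero.
Multiplication by $m$ gives an equivariant \'etale morphism $\mu\colon X_0\to J$.
The line bundle $M:=\mu^*\Theta+f^*K_Y$ is ample and descends to $X=X_0/G$.
The number $M^n$ is $K_Y^k$ times a constant that depends only on $n$, $k$, $m$ and $\psi$.

We have $K_{X_0}=f^*(K_Y+\lambda)$, where $\lambda$ is the nef class of the Hodge line bundle of $J$.
Apply Yau's Schwarz lemma \cite{Yau} to the period map and the K\"ahler--Einstein metric on $Y$.
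It shows that $cK_Y-\lambda$ is nef, for a constant $c$ that depends only on $n$.
Hence $K_{X_0}\cdot M^{n-1}$ is bounded as well.
The claim follows from the theorem of Koll\'ar and Matsusaka \cite{KM}.
\end{proof}

Theorem \ref{thm:aspherical} follows from Steps 3 and 4.
\end{proof}

\section{Open questions}

The remaining question in \cite[Section 7]{MST} asks whether the number of marked minimal models is upper semicontinuous.
It is not, for a reason familiar from Wilson's work on Calabi--Yau threefolds \cite{Wil}.
Let $F$ be a general quintic and consider
$$
X_t:=\{x_0x_1=x_2^2-tx_3^2,\ F=0\}\subset\mathbb P^5 .
$$
For general $t$, this threefold has ample canonical class and five nodes.
The two rulings of the quadric give two different projective small resolutions, and so $X_t$ has at least two marked minimal models.
The threefold $X_0$ has $A_1$-singularities along a smooth plane quintic, and blowing up this curve gives a smooth minimal model.
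Its $K$-trivial curves are numerically equivalent and cover a divisor, and so it has no flop.
By \cite{Kaw}, $X_0$ has exactly one marked minimal model.

Our proof of Theorem \ref{thm:aspherical} uses linearity in an essential way, although the statement makes sense without it.

\begin{question}
Does Theorem \ref{thm:aspherical} hold for arbitrary groups $\Gamma$?
\end{question}

Theorem \ref{thm:large} relies on the zeros of a twisted one-form being isolated, which may fail if the representation is only generically large.

\begin{question}
Does the homotopy type bound the number of marked minimal models of a variety of general type whose fundamental group is linear and generically large?
\end{question}

\end{document}
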